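\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,a4wide,enumerate,url}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{teoC}{Theorem C}
\newtheorem*{teoD}{Theorem D}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\RR}{\mathsf{R}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\inv}{^{-1}}
\newcommand{\rect}{\operatorname{rect}}

\begin{document}

\title{Squares in finite groups, with and without stability}
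\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite group and let $S\subseteq G\times G$ be a dense relation with few induced copies of a fixed bipartite pattern. We show that almost every element of a Bohr set of quasi-polynomial density is the side of polynomially many squares in $S$, and that a smaller Bohr set gives the optimal number of squares. This extends a theorem of Martin-Pizarro, Palac\'in and Wolf on almost stable relations in groups of bounded exponent, for which no bounds were given. The main tool is a quasi-polynomial Bogolyubov lemma for arbitrary finite groups. We also show that in boundedly generated groups every dense relation contains a positive proportion of all squares, which answers a question of Austin for these groups.
\end{abstract}

\maketitle

\section{Introduction}

Given a finite group $G$, a \emph{square of side $g$} in a relation $S\subseteq G\times G$ consists of four points
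\[ (x,y),\quad (xg,y),\quad (x,yg),\quad (xg,yg) \]
of $S$. The first three form a \emph{naive corner}, while the first, second and fourth form a \emph{BMZ corner}. Writing $\mu$ for the normalised counting measure, set
\[ t_S(g,h)=\mu\{(x,y) : (x,y),(xg,y),(x,yh),(xg,yh)\in S\}. \]
Then $\lambda_S(g)=t_S(g,g)$ is the density of squares of side $g$, and $\Lambda(S)=\E_g\lambda_S(g)$ is the density of all squares. The density of rectangles is $\rect(S)=\E_{g,h}t_S(g,h)$, which is at least $\mu(S)^4$ by Cauchy--Schwarz.

For abelian groups, the multidimensional Szemer\'edi theorem bounds $\Lambda(S)$ from below in terms of $\mu(S)$. In arbitrary groups such a bound is known for BMZ corners \cite{So13}. Austin \cite{Au16} proved one for naive corners in quasirandom groups, and asked whether it holds in all compact groups.

Martin-Pizarro, Palac\'in and Wolf \cite{MPW} approached squares through stability. Suppose that $\mu(S)\ge\delta$ and that $S$ induces sufficiently few half-graphs of height $k$. They showed that $\Lambda(S)$ is then bounded below in terms of $k$ and $\delta$. Their Theorem A states that, if $G$ also has exponent at most $r$, then $\lambda_S(g)\ge\eta$ for all but $\epsilon|H|$ elements $g$ of a subgroup $H$ of index at most $N$. The constants $\eta$ and $N$ depend on $k,r,\delta,\epsilon$ and are obtained by compactness. (A combinatorial treatment of some of these results is announced in \cite{MPW}; we have not seen it.)

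Our first purpose is to weaken both hypotheses of this theorem and to give strong bounds. A \emph{pattern} is an $\ell\times k$ zero-one matrix $F$ with pairwise distinct rows. Its \emph{density} $p_F(S)$ is the proportion of tuples $(x_1,\dots,x_\ell,y_1,\dots,y_k)$ for which $(x_i,y_j)\in S$ exactly when $F_{ij}=1$. The half-graph is the $k\times k$ pattern with $F_{ij}=1$ for $i\le j$, and bounded VC-dimension amounts to omitting some pattern.

A \emph{Bohr set} of \emph{rank} $d\ge1$ and \emph{radius} $\rho$ is a set
\[ B=\{g\in K : \|\chi_i(g)\|<\rho \text{ for } 1\le i\le d\}, \]
where $K$ is a subgroup of $G$ and the $\chi_i\colon K\to\mathbb R/\Z$ are homomorphisms. It has \emph{complexity} at most $P$ if $d$, $\log(1/\rho)$ and $\log[G:K]$ are all at most $P$. In that case $\mu(B)\ge e^{-P-P^2}$. Throughout, $C$ denotes a sufficiently large absolute constant, and all implied constants are absolute unless indicated otherwise.

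\begin{teoA}
Let $F$ be an $\ell\times k$ pattern and let $0<\delta,\epsilon\le1/2$. Consider a finite group $G$ and a relation $S\subseteq G\times G$ with $\mu(S)\ge\delta$.
\begin{enumerate}[(a)]
\item If $p_F(S)\le\delta^{Ck(k+\ell)}$, then there is a Bohr set $B$ of complexity at most $(k\log(1/\delta\epsilon))^C$ such that all but $\epsilon|B|$ elements $g$ of $B$ satisfy
\[ \lambda_S(g)\ge\delta^{Ck}. \]
\item If $p_F(S)\le\epsilon^{Ck(k+\ell)}$, then there is a Bohr set $B$ of complexity at most $\epsilon^{-Ck}$ such that all but $\epsilon|B|$ elements $g$ of $B$ satisfy
\[ \lambda_S(g)\ge\rect(S)-\epsilon\ge\delta^4-\epsilon. \]
\end{enumerate}
In both cases $B$ has radius at most $\epsilon$.
\end{teoA}

In a group of exponent at most $r$, a Bohr set of radius at most $1/r$ is a subgroup. Hence part (a) gives Theorem A of \cite{MPW} with
\[ \eta=\delta^{O(k)},\qquad N=\exp\big((k\log(r/\delta\epsilon))^{O(1)}\big), \]
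as soon as the density of half-graphs is at most $\delta^{Ck^2}$. Examples in Section \ref{S:squares} show that the hypothesis on $F$ cannot be dropped, that $\rect(S)$ is the optimal constant in (b), and that attaining it requires an exponentially small Bohr set. We also determine the shape of the bound for the total number of squares.

\begin{teoB}
Under the hypotheses of Theorem A(a), we have $\Lambda(S)\ge\delta^{Ck}$. Conversely, for each $k\ge7$ there are $k$-stable relations of arbitrarily small density $\delta$ with $\Lambda(S)=O_k(\delta^{k/2-1})$.
\end{teoB}

Our second purpose is to count squares with no hypothesis on $S$ other than density. Given a function $J\colon\N\to\N$, call $G$ a \emph{$J$-Jordan group} if, for every $D$, some subgroup of index at most $J(D)$ has abelian image in every irreducible representation of $G$ of degree at most $D$. Abelian groups are $J$-Jordan with $J=1$. Groups generated by $m$ elements are $J$-Jordan for some $J$ depending only on $m$. This follows from Jordan's theorem, since such groups have boundedly many subgroups of each index.

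\begin{teoC}
For every $J$ and $\delta>0$ there is some $c>0$ such that $\Lambda(S)\ge c$ whenever $G$ is a finite $J$-Jordan group and $S\subseteq G\times G$ has density at least $\delta$. In particular, this holds for all finite groups generated by $m$ elements, with $c=c(m,\delta)$.
\end{teoC}

We do not settle Austin's question for all finite groups. Proposition \ref{P:clique} shows that a positive answer, even for $2$-groups of class two, would solve an open problem of Alon and Gowers related to the density polynomial Hales--Jewett conjecture.

Theorem A rests on a result about a single subset of $G$.

\begin{teoD}
Let $0<\alpha,\epsilon\le1/2$ and let $A$ be a subset of density at least $\alpha$ in a finite group $G$. There is a Bohr set $B$ of radius at most $\epsilon$ and complexity at most $(\log(1/\alpha\epsilon))^C$ such that $\mu(A\cap Ag\inv)\ge\alpha^2/2$ for all but $\epsilon|B|$ elements $g$ of $B$. Moreover, $A\inv AA\inv A$ contains a Bohr set of complexity at most $(\log(2/\alpha))^C$.
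\end{teoD}

For abelian groups, bounds of this shape are due to Sanders \cite{Sa12} and to Kelley and Meka \cite{KM23}; see \cite{Fe26,HKL26} for recent improvements and \cite{KLM23} for alternating groups. For arbitrary finite groups, qualitative versions appear in \cite{Co20,CP24}, and Conant and Terry \cite{CT25} note that no effective proof was known. Since the relation $A\times G$ is $2$-stable, a subgroup of polynomial index in Theorem A(a) would imply the polynomial Bogolyubov conjecture in $\F_2^n$, which remains open \cite{HKL26}.

The proof of Theorem D follows the scheme of Kelley and Meka, as presented by Bloom and Sisask \cite{BS23}, and uses the sampling method of Croot and Sisask \cite{CS10}. The new ingredient is a non-abelian replacement for Chang's lemma (Lemma \ref{L:spectral}), which depends on the classification of finite simple groups. Theorems B and C do not use the classification.

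\textbf{Outline of the paper.} Section \ref{S:bohr} contains the background on Bohr sets and representations, and Theorem D is proved in Section \ref{S:periods}. Section \ref{S:patterns} describes relations with few copies of a pattern. Theorems A and B are derived in Section \ref{S:squares}. Section \ref{S:without}, which is independent of the others, is devoted to Theorem C.

\section{Bohr sets and monomial representations}\label{S:bohr}

Given a non-empty set $A$, we write $\mu_A$ for the uniform probability measure on $A$, and $\pi(A)=\E_{a\in A}\pi(a)$ for a unitary representation $\pi$.

Let $B$ be a Bohr set of rank $d$ and radius $\rho$ in the subgroup $K$. We denote by $B_\lambda$ the Bohr set with the same characters and radius $\lambda\rho$, so that $B_\lambda B_{\lambda'}\subseteq B_{\lambda+\lambda'}$. The set $B$ is symmetric and is a union of cosets of $[K,K]$. Thus $\pi(B)$ is self-adjoint and commutes with $\pi(K)$. If $\pi$ is an irreducible representation of $K$, then $\pi(B)=0$ unless $\dim\pi=1$.

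We call $B$ \emph{regular} if $|B_{1+\kappa}|\le(1+100d\kappa)|B|$ for $0\le\kappa\le1/(100d)$. In that case
\begin{equation}\label{E:regular}
\|\pi(b)\pi(B)-\pi(B)\|\le\|\mu_{bB}-\mu_B\|_1\le200d\kappa\qquad(b\in B_\kappa).
\end{equation}

\begin{fact}[{\cite[Lemmas 4.20 and 4.25]{TV06}, applied in $K/[K,K]$}]
If $\rho\le1/2$, then $|B|\ge\rho^d|K|$, and $B_\lambda$ is regular for some $\lambda$ in $[1/2,1]$.
\end{fact}

\begin{definition}
Let $Q\ge2$ and $\rho\le 1/2$. A Bohr set $B'\subseteq B$ of rank $d'$ and radius $\rho'$ in a subgroup $K'\le K$ is a \emph{$Q$-refinement} of $B$ if
\[ d'\le d+Q,\qquad (2d)^{-Q}\rho\le\rho'\le\rho,\qquad \log[K:K']\le Q\big(d\log(2d/\rho)\big)^6. \]
\end{definition}

\begin{remark}\label{R:chain}
Along a chain of $j$ successive $Q$-refinements, the quantity $d\log(2d/\rho)$ grows by a factor of at most $(jQ)^{O(1)}$. The last set in the chain is therefore a $(jQ)^{O(1)}$-refinement of the first. Also, a $K$-conjugate of a $Q$-refinement of $B$ is again one.
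\end{remark}

\begin{fact}\label{F:simple}
By the classification of finite simple groups and the bounds of Landazuri and Seitz \cite{LS74}, a non-abelian finite simple group $L$ with a non-trivial complex projective representation of degree at most $n$ is alternating or satisfies $\log|L|=O(\log^2 2n)$.
\end{fact}

The next lemma uses the standard analysis of primitive linear groups, as in \cite{Col08}. A related result is due to Nikolov and Pyber \cite{NP11}.

\begin{lemma}\label{L:monomial}
Every irreducible representation $\pi$ of degree $n$ of a finite group $G$ embeds in $\operatorname{Ind}_I^G\psi$, for some subgroup $I$ of index $\exp(O(\log^6 2n))$ and some linear character $\psi$ of $I$.
\end{lemma}

\begin{proof}
By Frobenius reciprocity, we need a subgroup of this index with a common eigenvector. As $\pi$ is induced from a primitive representation of a subgroup of index at most $n$, we may assume that $G\le\mathrm{GL}(V)$ is primitive with $\dim V\le n$. Normal subgroups then act homogeneously, so abelian normal subgroups lie in the group $Z$ of scalars of $G$.

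The Fitting subgroup $F$ has class at most two. Indeed, if its class were $c\ge3$, the term $\gamma_{c-1}(F)$ of its lower central series would be abelian, normal and non-central. Hence every $x$ in $F\setminus Z$ is conjugate to a non-trivial scalar multiple of itself, and has trace $0$. Representatives of $F/Z$ are thus orthogonal for the trace inner product, and $|F/Z|\le n^2$.

Let $L_1,\dots,L_s$ be the components of $G$. An irreducible constituent of $V$ under their product has the form $V_1\otimes\dots\otimes V_s$, with $V_i$ a faithful irreducible $L_i$-module. So $s\le\log_2n$. Call $L_i$ \emph{large} if $L_i/Z(L_i)\cong A_m$ with $m>4\log_2n+8$. By Fact \ref{F:simple}, every other component satisfies $\log|L_i/Z(L_i)|=O(\log^22n)$.

Let $L_i$ be large. It is not the double cover of $A_m$. There the lifts of $\lfloor m/4\rfloor$ Klein four-groups with disjoint supports generate an extraspecial group, which would force $\dim V_i\ge2^{\lfloor m/4\rfloor}>n$. So $L_i\cong A_m$ with $m\le n+1$, and $V_i$ is a constituent of a Specht module $S^\lambda$ of dimension at most $2n$. We may assume that the first row of $\lambda$ is at least as long as its first column.

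Suppose that the diagram of $\lambda$ has $w$ antidiagonals. Filling them one after another, each in any order, gives at least $2^{m-w}$ standard tableaux. So $m-w\le\log_22n$. If $w\ne\lambda_1$, then the diagram has a cell $(u,v)$ with $u,v\ge2$ and $u+v-1=w$. This gives $m\ge uv\ge2(w-1)$, which is impossible as $L_i$ is large. Hence $m-\lambda_1\le\log_22n$. In particular $\lambda$ is not self-conjugate, so $V_i=S^\lambda$, and $A_{\lambda_1}$ fixes a non-zero vector of $V_i$ by the branching rule.

It follows that the product $E$ of the large components has a subgroup $I_0$ of index $\exp(O(\log^32n))$ fixing a non-zero vector. We take $I=I_0Z$, and it remains to bound $[G:EZ]$. The quotient $G/EC_G(E)$ embeds in $\operatorname{Out}(E)$, whose order is at most $2^ss!$. Let $M$ be the product of $F$ and the remaining components, so that $\log|M/Z|=O(\log^32n)$. The generalised Fitting subgroup $EM$ contains its centraliser \cite[\S31]{As00}, so $C_G(E)/Z$ acts faithfully on $M$. The group $M/Z$ has at most $\log_2|M/Z|$ generators. Comparing determinants shows that an element of $M$ has at most $n$ conjugates in each coset of $Z$. Therefore
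\[ |C_G(E)/Z|\le(n|M/Z|)^{\log_2|M/Z|}=\exp(O(\log^62n)). \qedhere\]
\end{proof}

\section{Almost periods and popular differences}\label{S:periods}

We first show that a dense set has a spectral gap once it is restricted to a suitable Bohr set.

\begin{lemma}\label{L:spectral}
Let $B$ be a regular Bohr set in $K$ and let $T\subseteq B$ with $|T|\ge\tau|B|>0$. There are a regular $(\log(4/\tau))^{O(1)}$-refinement $B'$ of $B$ in a subgroup $K'$, an element $t_0$ of $K$ and a non-empty set $T'\subseteq t_0\inv T\cap B'$ with the following property. Every irreducible representation $\pi$ of $K'$ with $\|\pi(T')\|>1/2$ is one-dimensional and satisfies $|\pi(B')|\ge1/4$.
\end{lemma}

\begin{proof}
Start with $(B',T')=(B,T)$. Suppose that the current pair has $|T'|=\sigma|B'|$ with $\sigma\ge\tau$, and that the property fails for $\pi$. Then $\|\pi(T')\|>1/2$ and $\|\pi(B')\|<1/4$. Let $d'$ and $\rho'$ be the rank and radius of $B'$. By Plancherel's theorem (as in \cite{Go08}),
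\[ \dim\pi\le4|K'|/|T'|\le4\tau\inv(\rho')^{-d'}. \]
Embed $\pi$ in $\theta=\operatorname{Ind}_I^{K'}\psi$ using Lemma \ref{L:monomial}, and set $\kappa=10^{-5}/d'$. Let $D$ be a regular Bohr set in $I$, defined by $\psi$ and the characters of $B'$, with radius between $\kappa\rho'/2$ and $\kappa\rho'$. For $g$ in $K'$, the conjugate $D^g=gDg\inv$ lies in $B'_\kappa$ and is a $(\log(4/\tau))^{O(1)}$-refinement of $B'$.

We claim that $|T'\cap xD^g|\ge1.001\sigma|D|$ for some $x$ and $g$ in $K'$. Otherwise each measure $\mu_{T'}*\mu_{D^g}$ is bounded by $1.001/|B'|$. It is supported on $B'_{1+\kappa}$, a set of size at most $1.001|B'|$, so
\[ \|\mu_{T'}*\mu_{D^g}-\mu_{B'}\|_1\le2(1.001^2-1)<0.0045. \]
Let $(e_g)$ be the standard basis of $\theta$, indexed by a transversal of $I$ in $K'$. Elements of $K'$ act by monomial matrices with unimodular entries. Each element of $D^g$ multiplies $e_g$ by a scalar within $7\kappa$ of $1$. In the $\ell^1$-norm for this basis, we obtain
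\[ \|(\theta(T')-\theta(B'))e_g\|_1\le\|\theta(T')(e_g-\theta(D^g)e_g)\|_1+\|\mu_{T'}*\mu_{D^g}-\mu_{B'}\|_1\le0.005. \]
So $\theta(T')-\theta(B')$ has absolute column sums at most $0.005$, and its absolute row sums are at most $2$. By Schur's test its operator norm is at most $0.1$, contradicting the choice of $\pi$.

Now replace $(B',T')$ by $(D^g,x\inv T'\cap D^g)$. This multiplies $\sigma$ by at least $1.001$, so the process stops after $O(\log(4/\tau))$ steps. Remark \ref{R:chain} completes the proof.
\end{proof}

For abelian groups, statements like the following are due to Sanders \cite{Sa12} and to Schoen and Sisask \cite{SS16}.

\begin{prop}\label{P:periods}
Let $B$ be a regular Bohr set, let $A\subseteq B$ with $|A|\ge\beta|B|>0$, and let $E\subseteq G$ and $0<\eta\le1/2$. There is an $(\eta\inv\log(4/\beta))^{O(1)}$-refinement $B'$ of $B$ such that
\[ \big|\E_{a,b\in A}1_E(a\inv cb)-\E_{a,b\in A}1_E(a\inv b)\big|\le\eta\qquad\text{for all }c\in B'. \]
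\end{prop}

\begin{proof}
Let $B$ have rank $d$ in the subgroup $K$. Set
\[ N=\lceil\log(8/\beta\eta)\rceil,\quad \xi=\eta/(24N),\quad p=2+\log(1/\beta),\quad \kappa=1/(100d). \]
Put $B^+=B_{1+\kappa}$, so that $|B^+|\le2|B|$, and choose a regular $B_\lambda$ with $\kappa/(6N)\le\lambda\le\kappa/(3N)$. Define
\[ \Phi(x)=\E_{b\in A}1_E(x\inv b),\qquad \Psi(y)=\E_{a\in A}\Phi(ya). \]
We must bound $|\Psi(c\inv)-\Psi(1)|$. Bohr sets are symmetric, so we may bound $|\Psi(c)-\Psi(1)|$ instead.

For $\mathbf b$ in $K^m$, let $\Phi_{\mathbf b}(x)=\E_{i\le m}1_E(x\inv b_i)$. Call $\mathbf b$ \emph{good} if $\E_{x\in B^+}|\Phi_{\mathbf b}(x)-\Phi(x)|^p\le\xi^p$. By Hoeffding's inequality, for some $m=O(p\xi^{-2})$ at least half of the tuples in $A^m$ are good. For $t$ in $B_\lambda$ and $\mathbf b$ in $A^m$, the tuple $t\mathbf b$ lies in $(B^+)^m$. By the pigeonhole principle there is a tuple $\mathbf z$ for which
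\[ T=\{t\in B_\lambda : t\inv\mathbf z\text{ is good}\} \]
has size at least $\frac12(\beta/2)^m|B_\lambda|$. Note that $\Phi_{t\inv\mathbf z}(x)=\Phi_{\mathbf z}(tx)$. For $t$ in $T$ and $y$ in $B_\kappa$ we have $yA\subseteq B^+$, so H\"older's inequality gives
\[ |\E_{a\in A}\Phi_{\mathbf z}(tya)-\Psi(y)|\le(2/\beta)^{1/p}\xi\le3\xi. \]
Consequently $|\Psi(t\inv t'y)-\Psi(y)|\le6\xi$ whenever $t,t'\in T$ and $y,t\inv t'y\in B_\kappa$.

Apply Lemma \ref{L:spectral} to $T\subseteq B_\lambda$, obtaining a set $T'$ and a Bohr set $B''$ of rank $d''$ in $K''$. Let $w$ be the product of $N$ independent elements $t\inv t'$, with $t$ and $t'$ uniform in $T'$. Each factor lies in $T\inv T\subseteq B_{2\lambda}$, and $(2N+1)\lambda\le\kappa$. Hence
\begin{equation}\label{E:walk}
|\E_w\Psi(wc)-\Psi(c)|\le6N\xi=\eta/4\qquad(c\in B'').
\end{equation}
Let $\LL$ be the left regular representation on $\ell^2(K)$, and put $M_c=(\LL(c\inv)-1)(\LL(T')^*\LL(T'))^N$. Then
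\[ |\E_w\Psi(wc)-\E_w\Psi(w)|=|\E_{a\in A}M_c(\Phi1_{B^+})(a)|\le(2/\beta)^{1/2}\|M_c\|. \]
Let $B'=B''_{\kappa'}$ with $\kappa'=\beta\eta/(3200d'')$, and let $c\in B'$. Decompose $\LL$ into irreducible representations $\pi$ of $K''$. If $\|\pi(T')\|\le1/2$, then $M_c$ has norm at most $2\cdot4^{-N}\le\beta\eta/4$ on $\pi$. Otherwise $\pi$ is one-dimensional with $|\pi(B'')|\ge1/4$, and \eqref{E:regular} gives $|\pi(c)-1|\le800d''\kappa'=\beta\eta/4$. So $(2/\beta)^{1/2}\|M_c\|\le\eta/2$. We conclude by using \eqref{E:walk} for $c$ and for $1$.
\end{proof}

Let $\RR(g)u(x)=u(xg)$ be the right regular representation on $L^2(G,\mu)$. For $A\subseteq G$ and a Bohr set $B$, set
\[ r_A(g)=\mu(A\cap Ag\inv)=\langle1_A,\RR(g)1_A\rangle,\qquad e_A(B)=\|\RR(B)1_A\|^2. \]
Thus $e_A(B)$ is the mean of $r_A$ with respect to $\mu_B*\mu_B$, and $\mu(A)^2\le e_A(B)\le\mu(A)$.

\begin{theorem}\label{T:popular}
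Let $0<\alpha,\gamma,\epsilon\le1/2$ and let $A_1,\dots,A_s\subseteq G$ have density at least $\alpha$. Set $P=s\gamma\inv\log(1/\alpha\epsilon)$. There are regular Bohr sets $B$ and $B'$, of radius at most $\epsilon$ and complexity $P^{O(1)}$, such that all but $\epsilon|B'|$ elements $g$ of $B'$ satisfy
\[ |r_{A_j}(g)-e_{A_j}(B)|\le\gamma\,e_{A_j}(B)\qquad\text{for all }j\le s. \]
\end{theorem}

\begin{proof}
We iterate, starting from $B=G$ with the trivial character and radius $\epsilon$. Given a regular $B$ of rank $d$ in $K$, set $\kappa=10^{-5}\alpha^2\gamma/(sd)$ and $\kappa'=1/(100d)$. Choose regular dilates $B'\subseteq B_\kappa$ and $B''\subseteq B'_{\kappa'/2}$, each with at least half the radius of the set containing it. Put $\nu=\mu_{B''}*\mu_{B''}$.

Suppose that the conclusion fails for $B$ and $B'$. Then for some $j$ the inequality fails for more than $\epsilon|B'|/s$ elements of $B'$. Write $u=1_{A_j}$, $r=r_{A_j}$ and $e=e_{A_j}(B)$.

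\begin{claim}
For some $q_0=O(\gamma\inv\log(2s/\epsilon))$, we have $\|r\|_{L^{q}(\nu)}\ge(1+\gamma/10)e$ for all $q\ge q_0$.
\end{claim}

\begin{proof}[Proof of Claim 1]
Let $v=(1-\RR(B)^2)^{1/2}u$ and $f(g)=\langle v,\RR(g)v\rangle$ for $g$ in $K$. Since $\RR(B)$ commutes with $\RR(g)$, we have $r(g)-f(g)=\langle\RR(B)u,\RR(g)\RR(B)u\rangle$. By \eqref{E:regular},
\begin{equation}\label{E:close}
|r-e-f|\le\gamma e/100\qquad\text{on }B_\kappa.
\end{equation}
Each power $f^i$ is the matrix coefficient of $v^{\otimes i}$ in the representation $\pi_i=\RR^{\otimes i}$. With $v_i=\pi_i(B'')v^{\otimes i}$, it follows that $\E_\nu f^i=\|v_i\|^2\ge0$, and that for $x$ in $K$,
\[ \E_{h\sim\nu}f(xh)^i=\langle v_i,\pi_i(x)v_i\rangle\le\E_\nu f^i. \]
Let $p$ be the least even integer with $p\ge2\log(2s/\epsilon)$. By regularity, $\mu_{B'}\le2\mu_{B'_{1+\kappa'}}*\nu$. Hence
\[ 2\E_\nu f^p\ge\E_{g\in B'}f(g)^p\ge(\epsilon/s)(0.99\gamma e)^p, \]
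and so $\|f\|_{L^p(\nu)}\ge\gamma e/2$. Take an even $q_0$ between $4p/\gamma$ and $6p/\gamma$. All moments of $f$ are non-negative, so
\[ \E_\nu(1+f/e)^{q_0}\ge\binom{q_0}{p}(\gamma/2)^p\ge2^p. \]
Thus $\|e+f\|_{L^{q_0}(\nu)}\ge2^{\gamma/6}e$, and the claim follows from \eqref{E:close}.
\end{proof}

Set $\eta=\gamma/400$ and $E=\{g : r(g)\ge(1+\gamma/20)e\}$. Choose an integer $q=q_0+O(\gamma\inv\log(1/\gamma))$ with $q\ge q_0$ and $(1+\gamma/20)^q\le\frac\eta2(1+\gamma/10)^q$.

\begin{claim}
There is a set $A\subseteq B''$ with $|A|\ge\alpha^q|B''|/2$ and $\E_{a,b\in A}1_E(a\inv b)\ge1-\eta$.
\end{claim}

\begin{proof}[Proof of Claim 2]
Choose $x_1,\dots,x_q$ in $G$ uniformly and independently, and let $A=B''\cap\bigcap_ix_i\inv A_j$. Two given elements $a,b$ of $B''$ both lie in $A$ with probability $r(a\inv b)^q$. Let $n(A)$ be the number of pairs $(a,b)$ in $A\times A$ with $a\inv b\notin E$. By Claim 1,
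\[ \E\,\frac{|A|^2-\eta\inv n(A)}{|B''|^2}\ge\E_\nu r^q-\eta\inv(1+\gamma/20)^qe^q\ge\frac{e^q}2\ge\frac{\alpha^{2q}}2. \]
Any outcome attaining at least the expectation will do.
\end{proof}

Proposition \ref{P:periods}, followed by a dilation, gives a regular $P^{O(1)}$-refinement $B^*$ of $B''$ such that $\E_{a,b\in A}1_E(a\inv cb)\ge1-2\eta$ for every $c$ in $B^*B^*$. Therefore
\[ \|\RR(B^*)\RR(A)u\|^2=\E_{a,b\in A}\,\E_{c,c'\in B^*}r(a\inv c\inv c'b)\ge(1-2\eta)(1+\gamma/20)e\ge(1+\gamma/25)e. \]
By convexity, there is some $a$ in $A$ for which $B^\sharp=a\inv B^*a$ satisfies $e_{A_j}(B^\sharp)\ge(1+\gamma/25)e$.

The other energies barely decrease. As $B^\sharp\subseteq B_\kappa$, inequality \eqref{E:regular} gives $\|\RR(B)1_{A_i}\|\le\|\RR(B^\sharp)1_{A_i}\|+200d\kappa$ for every $i$, whence
\[ e_{A_i}(B^\sharp)\ge e_{A_i}(B)-400d\kappa\ge\Big(1-\frac\gamma{250s}\Big)e_{A_i}(B). \]
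Replacing $B$ by $B^\sharp$ thus multiplies $\prod_ie_{A_i}(B)$ by at least $1+\gamma/30$. This product lies between $\alpha^{2s}$ and $1$, so the iteration stops after $O(P)$ steps. The bound on the complexity follows from Remark \ref{R:chain}.
\end{proof}

\begin{proof}[Proof of Theorem D]
The first statement is the case $s=1$, $\gamma=1/2$ of Theorem \ref{T:popular}. For the second, take $\epsilon=1/4$. Then $D=B'\cap A\inv A$ has at least $3|B'|/4$ elements. Let $d$ be the rank of $B'$ and let $c\in B'_{1/(1000d)}$. The sets $D$ and $cD$ lie in a common set of size at most $1.1|B'|$, so they meet. Hence $c\in DD\inv\subseteq A\inv AA\inv A$.
\end{proof}

\section{Stability and almost omitted patterns}\label{S:patterns}

Write $S_x=\{y : (x,y)\in S\}$. The only consequence of stability that we need is that these fibres fall into few clusters. Lemmas of this kind go back to Alon, Fischer and Newman \cite{AFN07}; see also \cite{AFZ19}. We include a proof in order to obtain an exponent linear in $k$.

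\begin{lemma}\label{L:clusters}
Let $F$ be an $\ell\times k$ pattern, let $0<\kappa\le10^{-3}$, and suppose that $p_F(S)\le\kappa^{5k(k+\ell)}$. There are a partition $G=X_0\cup\dots\cup X_m$ with $m\le\kappa^{-2k}$ and sets $Y_1,\dots,Y_m\subseteq G$ such that $\mu(X_0)\le\kappa$, and $\mu(S_x\triangle Y_i)\le\kappa$ for all $i\ge1$ and $x\in X_i$.
\end{lemma}

\begin{proof}
Suppose not, and set
\[ M=\lfloor\kappa^{-2k}\rfloor+1,\qquad N=\lceil2M/\kappa\rceil,\qquad n=\lceil\kappa\inv\log(2M^2)\rceil. \]
Then $N\le\kappa^{-4k}$ and $k\le n\le5k\kappa\inv\log(1/\kappa)\le\kappa^{-3k}$. Choose $x_1,\dots,x_N,y_1,\dots,y_n$ in $G$ uniformly and independently.

Go through the $x_i$ in order, retaining $x_i$ if its fibre differs in measure more than $\kappa$ from every fibre retained so far. While fewer than $M$ have been retained, each new element is retained with probability more than $\kappa$. By Markov's inequality, we retain $M$ elements with probability at least $1/2$. Given these, the $y_j$ fail to distinguish two of their fibres with probability at most $\binom M2e^{-\kappa n}\le1/4$.

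So with probability at least $3/8$ the matrix $(1_S(x_i,y_j))$ has at least $M$ distinct rows. Now
\[ \sum_{i<k}\binom ni\le(en/k)^k\le\kappa^{-2k}<M, \]
so by the Sauer--Shelah lemma some $k$ columns are shattered. As the rows of $F$ are distinct, the matrix then contains $F$ on $\ell$ distinct rows and $k$ distinct columns. This has probability at most $N^\ell n^kp_F(S)\le\kappa^3$, a contradiction.
\end{proof}

\section{Corners and squares}\label{S:squares}

\begin{proof}[Proof of Theorem A(a) and of the lower bound in Theorem B]
Apply Lemma \ref{L:clusters} with $\kappa=\delta^2/1000$. Counting the points of $S$ gives
\[ \delta\le2\kappa+\delta/2+\sum_{i\ge1,\ \mu(Y_i)\ge\delta/2}\mu(X_i). \]
So for some $i\ge1$ the sets $X=X_i$ and $Y=Y_i$ satisfy $\mu(X)\ge\delta\kappa^{2k}/4=\delta^{O(k)}$ and $\mu(Y)\ge\delta/2$. If $x$ and $xg$ lie in $X$, then $S_x\cap S_{xg}$ misses a subset of $Y$ of measure at most $2\kappa$. Hence, for every $g$,
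\begin{equation}\label{E:key}
\lambda_S(g)\ge r_X(g)\big(r_Y(g)-4\kappa\big).
\end{equation}

The functions $r_X$ and $r_Y-\mu(Y)^2$ are positive definite, so their product has non-negative mean. Averaging \eqref{E:key} gives $\Lambda(S)\ge\mu(X)^2(\delta^2/4-4\kappa)$, which is the lower bound in Theorem B.

Next apply Theorem \ref{T:popular} to $X$ and $Y$, with $\gamma=1/2$ and $\alpha=\delta\kappa^{2k}/4$. For all but $\epsilon|B'|$ elements $g$ of $B'$, we have $r_X(g)\ge\mu(X)^2/2$ and $r_Y(g)\ge\delta^2/8$. For these, \eqref{E:key} gives $\lambda_S(g)\ge\delta^2\mu(X)^2/20$.
\end{proof}

\begin{proof}[Proof of Theorem A(b)]
Apply Lemma \ref{L:clusters} with $\kappa=\epsilon/1000$, and set $S'=\bigcup_{i\ge1}X_i\times Y_i$. Then $\mu(S\triangle S')\le2\kappa$, so $|t_S-t_{S'}|\le8\kappa$ everywhere. Moreover,
\[ t_{S'}(g,h)=\sum_{i\ge1}r_{X_i}(g)r_{Y_i}(h)+\sum_{1\le i<j}\big(r_{X_i\cup X_j}-r_{X_i}-r_{X_j}\big)(g)\,r_{Y_i\cap Y_j}(h). \]
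This is a signed sum of at most $2m^2$ products $r_U(g)r_V(h)$, involving at most $2m^2$ sets.

Apply Theorem \ref{T:popular} with $\alpha=\gamma=\kappa/m^2$ to $G$ and to those of these sets which have density at least $\alpha$. The resulting Bohr sets have complexity $\epsilon^{-O(k)}$. For all but $\epsilon|B'|$ elements $g$ of $B'$, each of our sets $U$ satisfies $|r_U(g)-e_U(B)|\le\kappa/m^2$; for sets of density less than $\alpha$ this is automatic. With $\nu=\mu_B*\mu_B$, every such $g$ satisfies
\[ |\lambda_{S'}(g)-\E_{g',h\sim\nu}t_{S'}(g',h)|\le4\kappa. \]

For fixed $h$, the function $t_{S'}(\cdot,h)$ is an average of functions $r_U$, and $\E_\nu r_U\ge\mu(U)^2=\E_{g\in G}r_U(g)$. So its mean does not increase when $\nu$ is replaced by the uniform measure on $G$. The same holds in the second variable, and hence $\E_{g',h\sim\nu}t_{S'}(g',h)\ge\rect(S')$. Altogether, $\lambda_S(g)\ge\rect(S)-20\kappa$.
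\end{proof}

We now turn to the examples mentioned in the introduction.

\begin{example}[The hypothesis is needed]
Let $G=\F_3^n$ and $S=\{(x,y) : x\cdot y=0\}$, a relation of density at least $1/3$. The side of any square in $S$ satisfies $g\cdot g=0$. This quadratic form is non-zero on every subspace of dimension greater than $n/2$, and so fails to vanish on at least a third of its elements. The conclusion of Theorem A therefore fails for $\epsilon<1/3$ and large $n$.
\end{example}

\begin{example}[The constant in (b) is optimal]
Let $S_0$ be a relation on a finite set $V$ with $p_F(S_0)=0$. Choose $\phi,\psi\colon G\to V$ at random and let $S=\{(x,y) : (\phi(x),\psi(y))\in S_0\}$. Then $p_F(S)=0$. By the bounded differences inequality, as $|G|\to\infty$, with high probability both $\rect(S)$ and every $\lambda_S(g)$ with $g\ne1$ equal $\rect(S_0)+o(1)$. Every finite relation omits some pattern, so taking $S_0$ quasirandom shows that $\delta^4$ cannot be improved uniformly in $F$ either.
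\end{example}

\begin{example}[An exponential bound in (b) is needed]
Let $G=\F_2^{n+N}$ with $N$ much larger than $n$. Form $A$ by including each $x$ independently with probability $\frac12+\frac1{2n}\sum_{i\le n}(-1)^{x_i}$, and let $S=A\times G$. As $N\to\infty$, with high probability $\rect(S)=\frac14+o(1)$ and
\[ \lambda_S(g)=\frac14+\frac1{4n^2}\sum_{i\le n}(-1)^{g_i}+o(1)\qquad\text{for all }g\ne0. \]
On a subgroup of index at most $2^{\sqrt n}$, at least $n-\sqrt n$ of the first $n$ coordinates are independent. By the central limit theorem, the sum above is at most $-\sqrt n$ on a proportion of this subgroup which is bounded away from $0$. For $\epsilon=n^{-3/2}/5$, the index in (b) must therefore be at least $\exp(\Omega(\epsilon^{-1/3}))$.
\end{example}

The last construction adapts Behrend's \cite{Be46}.

\begin{proof}[Proof of the upper bound in Theorem B]
Let $s=k-4$ and let $q$ be large. Choose $R\le sq^2$ such that the sphere $A=\{a\in\Z^s : |a|^2=R\}$ has at least $q^{s-2}/s$ points. Set $n=4sq+1$ and $G=(\Z/n\Z)^s$, and let $S$ consist of the pairs $(x,y)$ with $x-y\in A$ modulo $n$. Its density $\delta$ lies between $\Omega_s(n^{-2})$ and $2/n$.

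A square of side $g$ gives a progression $a-g,a,a+g$ in $A$ modulo $n$. It lifts to a progression on the sphere, so $g=0$. Hence $\Lambda(S)=\delta n^{-s}=O_k(\delta^{k/2-1})$.

Suppose that $(x_i,y_j)\in S$ exactly when $i\le j$, for $i,j\le k$. Translate so that $y_k=0$, lift each $x_i$ to $A$, and then lift each $y_j$ to $x_1-A$. The coordinates of $x_i-y_j$ are at most $3sq$ in absolute value, so $x_i-y_j$ lies in $A$ modulo $n$ only if it lies in $A$. The matrix $(|x_i-y_j|^2-R)$ thus vanishes exactly for $i\le j$, and has rank $k-1=s+3$. Expanding the square shows that its rank is at most $s+2$. So $S$ is $k$-stable.
\end{proof}

\section{Squares without stability}\label{S:without}

In abelian groups, squares can be encoded as simplices in a $3$-uniform hypergraph \cite{So04}. We give an encoding valid in every group, in which one pair of vertices is confined to a sparse graph. The Jordan condition makes this graph mix well enough for the infinitary removal argument of Tao \cite{Ta07} and Austin \cite{Au10}.

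Suppose that Theorem C fails for some $J$ and $\delta$. An ultraproduct of counterexamples is a group $G$ with an internal relation $S$ such that $\mu(S)\ge\delta$ and $\Lambda(S)=0$. Here $\mu$ is now the Loeb measure, for which we refer to \cite[Section 2]{MPW}. All computations with internal objects take place in the finite groups, and are followed by a limit along the ultrafilter.

Taking normal cores and intersections, we obtain internal normal subgroups $H_1\ge H_2\ge\cdots$ of finite index such that the internal commutator subgroup $N_n=[H_n,H_n]$ acts trivially in all irreducible representations of $G$ of degree at most $n$. By inducing representations from $H_n$ to $G$, we see that:
\begin{itemize}
\item[$(\dagger)$] for all $n$ and $D$ there is some $n'\ge n$ such that every irreducible representation of $H_n$ of degree at most $D$ is trivial on $N_{n'}$.
\end{itemize}

Let $\Omega$ be the set of tuples $(z_1,z_2,z_3,z_4)$, where $z_1=(a,a')$ and $z_2=(b,b')$ lie in $G^2$, the elements $z_3=c$ and $z_4=d$ lie in $G$, and
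\[ a'b=b'a. \]
Put $x=ac$, $y=bc$ and $g=(b'ac)\inv d$. The triple $(x,y,g)$ is uniformly distributed on $G^3$, and
\begin{align*}
(xg,y)&=(b'^{-1}d,\,bc), & (x,yg)&=(ac,\,a'^{-1}d),\\
(xg,yg)&=(b'^{-1}d,\,a'^{-1}d), & (x,y)&=(ac,\,bc).
\end{align*}
In this order, the $i$th vertex of the square does not depend on $z_i$.

Let $\Omega_n\subseteq\Omega$ be defined by $g\in H_n$, and let $X\subseteq\Omega$ be defined by $g=1$. When the other three variables are fixed, $z_i\mapsto g$ is a bijection onto $G$. So there is a unique map $\pi_i\colon\Omega_n\to X$ which changes only $z_i$. It preserves the uniform measure and all coordinates modulo $H_n$. For bounded measurable real functions on $X$, set
\[ \Lambda_n(f_1,\dots,f_4)=\int_{\Omega_n}\prod_{i=1}^4f_i\circ\pi_i,\qquad \Lambda_\infty=\lim_n\Lambda_n, \]
with the limit taken along a fixed non-principal ultrafilter. We say that $f_i$ is in \emph{slot} $i$, and we identify sets with their indicator functions. For functions bounded by $1$, these forms are bounded by $\|f_i\|_1$ for each $i$. The set $\hat S=\{(z_1,\dots,z_4)\in X : (ac,bc)\in S\}$ satisfies
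\begin{equation}\label{E:null}
\mu(\hat S)\ge\delta,\qquad \Lambda_n(\hat S,\hat S,\hat S,\hat S)\le[G:H_n]\,\Lambda(S)=0.
\end{equation}

A \emph{move of type $i$} changes $z_i$ alone while staying in $\Omega_n$. A \emph{block} is a connected component of $\Omega_n$ under moves. Each block has the form $\Gamma\times cH_n\times dH_n$, where $\Gamma$ is the edge set of a connected component of the bipartite graph $a'b=b'a$ between two cosets of $H_n\times H_n$. For a function $\phi$ of $z_1$, let $P_m\phi$ be its average over cosets of $N_m\times N_m$.

\begin{lemma}\label{L:mixing}
Let $n$, $D$ and $n'$ be as in $(\dagger)$, and consider the above graph between two cosets of $H_n\times H_n$ which are joined by an edge. If $\phi$ and $\psi$ are internal and bounded by $1$, then the average over the edges satisfies
\[ |\E\,\phi(z_1)\psi(z_2)|\le\|\Pi\phi\|_2+D\inv+\|(P_{n'}-P_n)\phi\|_2, \]
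where $\Pi\phi$ is the average of $\phi$ over the connected components.
\end{lemma}

\begin{proof}
Fix an edge $((a_0,a_0'),(b_0,b_0'))$ and put $h=b_0a_0\inv$. Parametrise the two cosets by
\[ (a,a')=(ua_0,\ a_0'hu'h\inv),\qquad (b,b')=(hva_0,\ a_0'hv'), \]
with $u,u',v,v'$ in $H_n$. This respects the cosets of $N_m\times N_m$ for $m\ge n$, and the equation becomes $u'v=v'u$. The neighbours of $(u,u')$ are thus the pairs $(ku,u'k)$ with $k$ in $H_n$. So the adjacency operator is the self-adjoint operator $\E_kU(k\inv,k)$, where $U$ is the representation of $H_n\times H_n$ given by $U(k,k')\phi(u,u')=\phi(k\inv u,u'k')$.

By Schur orthogonality (compare \cite[Section 4]{Au16}), this operator vanishes on an irreducible $\pi\boxtimes\pi'$ unless $\pi\cong\pi'$. In that case it is $1/\dim\pi$ times the flip of the two factors. The summands with $\dim\pi=1$ make up its fixed space, which is the range of $\Pi$. Those with $1<\dim\pi\le D$ lie in the range of $P_{n'}-P_n$. On all others it has norm at most $1/D$.
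\end{proof}

Let $I$ be a non-empty subset of $\{1,2,3,4\}$. An internal function on $\Omega_n$ is \emph{$I$-insensitive} if it is unchanged by moves of every type in $I$. It then equals $f\circ\pi_i$ for each $i$ in $I$, where $f$ is its restriction to $X$. Let $\Phi_I$ be the $\sigma$-algebra on $X$ generated by these restrictions, as $n$ varies. Thus $\Phi_{\{i\}}$ contains all internal sets. By approximation, a $\Phi_I$-measurable factor may be moved between slots in $I$ without changing $\Lambda_\infty$. Set $\Phi_I^+=\bigvee_{j\notin I}\Phi_{I\cup\{j\}}\subseteq\Phi_I$.

\begin{prop}\label{P:independence}
Let $1\le|I|\le3$ and let $f$ be a bounded $\Phi_I$-measurable function with $\E(f\mid\Phi_I^+)=0$. Then $\Lambda_\infty$ vanishes when $f$ is in one slot of $I$, the constant $1$ is in the other slots of $I$, and arbitrary bounded functions $f_j$ are in the slots $j\notin I$.
\end{prop}

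\begin{proof}
We may assume that all functions are bounded by $1$ and that the $f_j$ are internal. Given $\zeta>0$, replace $f$ by an approximation, within $\zeta$ in $L^2$, which is the restriction of an $I$-insensitive function $F$ on $\Omega_n$ with $|F|\le1$, for all large $n$. Put $F_j=f_j\circ\pi_j$. If each $\phi_j$ is $(I\cup\{j\})$-insensitive on $\Omega_n$ and bounded by $1$, then
\begin{equation}\label{E:test}
\Big|\int_{\Omega_n}F\prod_{j\notin I}\phi_j\Big|=\Big|\int_XF\prod_{j\notin I}\phi_j\Big|\le\zeta.
\end{equation}
Note that the $\phi_j$, and their signs, may be chosen separately on each block.

Suppose first that $I$ contains both or neither of $1$ and $2$. On a block, the variables indexed by $I$ are then independent of the others, and $F$ does not depend on them. On each block, fix these variables so as to maximise the absolute value of the average of $F\prod_{j\notin I}F_j$. This makes each $F_j$ $(I\cup\{j\})$-insensitive, so $|\Lambda_n|\le\zeta$ by \eqref{E:test}.

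By symmetry, the remaining case is $2\in I$ and $1\notin I$. Let $W=\{3,4\}\setminus I$. View $F$ as a function of $(z_1,z_3,z_4)\in G^4$, which does not depend on $n$, and $F_1$ as a function of $(z_2,z_3,z_4)$. For $l$ in $W$, replace $z_l$ by two independent elements $z_l^0,z_l^1$ of its coset of $H_n$. Denote by $F^\Box$ the product of the resulting $2^{|W|}$ values of $F$, and similarly for other functions. We apply Cauchy--Schwarz once for each $l$ in $W$, which eliminates $F_l$, and then use Lemma \ref{L:mixing} in the variables $(z_1,z_2)$. This gives
\begin{equation}\label{E:CS}
|\Lambda_n|^{2^{|W|}}\le|\E\,F^\Box(z_1)F_1^\Box(z_2)|\le\|\Pi F^\Box\|_2+D\inv+\big(w(n,n')-w(n,n)\big)^{1/2},
\end{equation}
where $w(n,m)=\|P_mF^\Box\|_2^2$. Here the norms are taken over all the variables, with $F^\Box$ formed using the cosets of $H_n$.

We have $\|\Pi F^\Box\|_2^2=\E\,F^\Box(z_1)F^\Box(z_1')$, where $z_1$ and $z_1'$ lie in the same component. On each block, fix $z_1'$ and the $z_l^1$ so as to maximise the absolute value of the remaining average. One factor is $F$ itself, and each of the others is $(I\cup\{j\})$-insensitive for some $j$ in $\{1\}\cup W$. So $\|\Pi F^\Box\|_2^2\le\zeta$ by \eqref{E:test}.

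Finally, $w(n,m)$ is non-decreasing in $m$, as the projections $P_m$ increase. It is also non-decreasing in $n$. Indeed, it is the average of $\big(F(z_1,\cdot)F(z_1',\cdot)\big)^\Box$ over pairs $z_1,z_1'$ in a common coset of $N_m\times N_m$. In each variable $z_l$ with $l\in W$, this average is the squared norm of a conditional expectation onto the cosets of $H_n$, and so it grows when the cosets are refined. Thus
\[ w(n,n)\le w(n,n')\le w(n',n')\le1, \]
and the last term of \eqref{E:CS} tends to $0$ as $n\to\infty$. Since $\zeta$ and $D$ are arbitrary, the proposition follows.
\end{proof}

For $1\le i,k\le4$, let $\Psi_i^k$ be the join of the $\Phi_I$ with $i\in I$ and $|I|=k$. Theorem C follows from the case $k=1$ of the next proposition, which contradicts \eqref{E:null}.

\begin{prop}
If $A_i\in\Psi_i^k$ for $1\le i\le4$ and $\Lambda_\infty(A_1,\dots,A_4)=0$, then $\mu(\bigcap_iA_i)=0$.
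\end{prop}

\begin{proof}
For $k=4$, all four sets can be moved to one slot, and the statement is clear. We proceed by downward induction, so let $k\le3$. Below, $I$ ranges over the sets of size $k$, and $f_I$ denotes a bounded $\Phi_I$-measurable function placed in a slot of $I$. The letter $v$ denotes a choice of a bounded $\Psi_j^{k+1}$-measurable factor in each slot $j$.

Every set other than $I$ of size at least $k$ has an element outside $I$. After approximating $v$ by sums of products and moving factors, Proposition \ref{P:independence} therefore gives
\begin{equation}\label{E:replace}
\Lambda_\infty\Big(v\prod_If_I\Big)=\Lambda_\infty\Big(v\prod_I\E(f_I\mid\Phi_I^+)\Big).
\end{equation}
Using only slot $i$, this shows that $\E(\prod_{I\ni i}f_I\mid\Psi_i^{k+1})=\prod_{I\ni i}\E(f_I\mid\Phi_I^+)$. By linearity and approximation, we deduce that for every bounded $\Psi_i^k$-measurable function $h$ in slot $i$,
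\begin{equation}\label{E:sticky}
\E(h\mid\Psi_i^{k+1})=0\quad\Longrightarrow\quad\Lambda_\infty\Big(v\,h\prod_{I\not\ni i}f_I\Big)=0.
\end{equation}

Choose finite partitions $\mathcal P_I\subseteq\Phi_I$ of $X$, and let $\mathcal A_i$ be generated by $\Psi_i^{k+1}$ and the $\mathcal P_I$ with $i\in I$. Set
\[ A_i'=\{\E(1_{A_i}\mid\mathcal A_i)>4/5\}. \]
For suitable partitions, all $\mu(A_i\triangle A_i')$ are as small as we wish. It thus suffices to show that $\mu(\bigcap_iA_i')=0$.

The function $h=1_{A_i'}(1_{A_i}-\E(1_{A_i}\mid\mathcal A_i))$ has zero conditional expectation on $\Psi_i^{k+1}$, even after multiplication by cells of the $\mathcal P_I$ with $i\in I$. Each $A_j'$ is a finite disjoint union of intersections of cells with sets in $\Psi_j^{k+1}$. So \eqref{E:sticky} shows that $\Lambda_\infty$ vanishes with $h$ in slot $i$ and $A_j'$ in each slot $j\ne i$. It follows that replacing $A_i'$ by $A_i'\setminus A_i$ multiplies $L=\Lambda_\infty(A_1',\dots,A_4')$ by at most $1/5$. By the union bound,
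\[ L\le\Lambda_\infty(A_1,\dots,A_4)+\tfrac45L, \]
and so $L=0$.

Now fix a cell $C_I$ of each $\mathcal P_I$. On $\bigcap_{I\ni i}C_I$, the set $A_i'$ agrees with some $B_i\in\Psi_i^{k+1}$. As $L=0$, we have $\Lambda_\infty(\prod_iB_i\prod_IC_I)=0$. By \eqref{E:replace}, this remains true when each $C_I$ is replaced by $\hat C_I=\{\E(1_{C_I}\mid\Phi_I^+)>0\}$. The set $\hat C_I$ contains $C_I$ up to a null set, and it belongs to $\Psi_i^{k+1}$ for $i\in I$. The induction hypothesis yields $\mu(\bigcap_iB_i\cap\bigcap_IC_I)=0$. Summing over the choices of cells gives $\mu(\bigcap_iA_i')=0$.
\end{proof}

We finish by explaining the difficulty with groups that are not covered by Theorem C. A problem of Alon \cite{Al24} and Gowers asks whether every family of graphs on $n$ labelled vertices, no two of which have a non-empty clique as their symmetric difference, has density $o(1)$. It is recorded as open in \cite[Problem 1.6]{RDT26}.

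\begin{prop}\label{P:clique}
Suppose that for every $\delta>0$ there is some $c>0$ such that, in each finite group of class two and exponent four, every relation of density at least $\delta$ has naive corners of density at least $c$. Then the problem of Alon and Gowers has a positive answer.
\end{prop}

\begin{proof}
Let $V=\F_2^n$, and let $W$ be the $\F_2$-space of graphs on $n$ labelled vertices. Define a bilinear map $\beta\colon V\times V\to W$ by $\beta(v,v')_{ij}=v_iv_j'$ for $i<j$, and make $G=W\times V$ into a group by
\[ (w,v)(w',v')=(w+w'+\beta(v,v'),\,v+v'). \]
If $g=(w,v)$, then $g^2=(\beta(v,v),0)$ is central, and $\beta(v,v)$ is the clique on the support of $v$.

Given a family $\mathcal G\subseteq W$ of density at least $\delta$, let $S=\{(x,y) : xy\inv\in\mathcal G\times V\}$. If $(xg,y)$ and $(x,yg)$ lie in $S$, then $xgy\inv$ and $xg\inv y\inv$ lie in $\mathcal G\times V$, and they differ by $g^2$. If no two members of $\mathcal G$ differ by a non-empty clique, then $v$ has at most one non-zero coordinate. Hence $c\le(n+1)2^{-n}$, which bounds $n$ in terms of $\delta$.
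\end{proof}

\end{document}
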